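\documentclass[11pt]{article}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}

\title{Rationality does not specialize among orbifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\C{\text{\bf C}}
\def\P{\text{\bf P}}
\def\Z{\text{\bf Z}}
\def\arrow{\rightarrow}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ext}{Ext}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}
\maketitle

By an {\it orbifold }we mean a complex variety which is, \'etale locally,
the quotient of a smooth variety by a finite group. For many purposes,
such as Poincar\'e duality and Hodge theory with rational coefficients,
projective orbifolds are as good as smooth projective varieties. We ask
whether they are also as good for the study of rationality in families.
Suppose that a flat family of projective orbifolds has rational geometric
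generic fiber. Must every fiber be rational?

For smooth varieties the answer is yes, by Kontsevich and Tschinkel
\cite[Theorem 1]{KT}. Their work followed that of Nicaise and Shinder on
stable rationality, which also allows ordinary double points \cite{NS}.
Kresch and Tschinkel defined a specialization map for orbifolds viewed as
Deligne--Mumford stacks \cite[section 9]{KrT}. That does not decide our
question, because a flat family of orbifolds need not come from a smooth
family of stacks. The standard example is the degeneration of $\P^2$ to
the weighted projective plane $\P(1,1,4)$ \cite{Manetti, HP}.

Quotient singularities are klt. So the answer is yes in dimension at most
3, by the theorems of de Fernex and Fusi \cite[Theorem 1.3]{DFF} and
Hacon and M\textsuperscript{c}Kernan \cite[Corollary 1.5]{HM}. In higher
dimensions, Totaro found irrational limits of rational varieties with klt
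singularities \cite[Corollary 4.1]{Totarohyper}, and then with terminal
singularities in dimension at least 5 \cite{Totaroterminal}. Perry gave a
terminal example of dimension 4 \cite{Perry}. Totaro's limits are cones
over smooth varieties that are not stably rational, so that the
irrationality can already be seen in one singular point. Neither these
limits nor Perry's are orbifolds.

We show here that, in every dimension at least 4, smooth rational
varieties can degenerate to an orbifold which is not stably rational
(Theorem \ref{main}). This can happen without any change in the
cohomology ring with coefficients in $\Z[1/2]$. It can also happen with a
Gorenstein limit. On the other hand, rationality does specialize to
orbifolds whose singular locus has codimension at least 3 (Theorem
\ref{rigid}). Together, these results settle the question for each of the
usual classes of singularities. Among all orbifolds, and among canonical
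orbifolds, rationality specializes exactly in dimensions at most 3. Among
terminal orbifolds, it specializes in all dimensions.

The examples rest on the fact that $\P(1,1,4)$ is a cone over a conic.
Over a function field, the conic need not have a rational point, although
the plane which degenerates to the cone is still rational. In this way
every conic bundle over a rational variety appears, up to stable
birational equivalence, as an orbifold limit of rational orbifolds
(Theorem \ref{conic}).

Two questions are left open. Does unirationality specialize among
orbifolds? (See Corollary \ref{uni}.) Can projective space itself
degenerate to an irrational orbifold?

\section{The examples}

\begin{theorem}
\label{main}
For each $n\geq 4$, there is a flat projective morphism
$f\colon X\arrow A^1_{\C}$ of relative dimension $n$ such that the fiber
$X_t$ is smooth and rational for every $t\neq 0$, while $X_0$ is an
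orbifold which is not stably rational. Moreover, we can arrange either
one of the following properties.
\begin{enumerate}
\item[(1)] The restriction $H^*(X,\Z[1/2])\arrow H^*(X_t,\Z[1/2])$ is an
isomorphism for every $t$, including $t=0$.
\item[(2)] The orbifold $X_0$ has only hypersurface singularities. In
particular, it is Gorenstein and canonical.
\end{enumerate}
\end{theorem}

In both cases, a resolution of $X_0$ has nonzero torsion in
$H^3(-,\Z)$. So retract rationality and universal $CH_0$-triviality of a
smooth model also fail to specialize among orbifolds.

\begin{proof} (Theorem \ref{main})

It is enough to treat $n=4$, since all the properties in the theorem are
preserved when the family is multiplied by $\P^{n-4}$. For a vector
bundle $E$, we write $\P(E)$ for the bundle of lines in $E$.

We use the following theorem of Artin and Mumford
\cite[section 4]{AM}; see also \cite{Prokhorov}. There is a smooth
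projective 3-fold $V$, a conic bundle over a smooth projective rational
surface $B$, whose discriminant $\Delta\subset B$ is the disjoint union
of two smooth curves, and such that $H^3(V,\Z)$ has nonzero 2-torsion.
It follows that $V$ is not stably rational. Concretely, $V\subset\P(F)$
is defined by a symmetric map $\varphi\colon F\arrow F^*\otimes M$, where
$F$ is a vector bundle of rank 3 on $B$, $M$ is a line bundle, and the
zero scheme of $\det\varphi$ is the smooth curve $\Delta$.

Since $\Delta$ is smooth, $\varphi$ has rank at least 2 everywhere. So
\'etale locally on $B$, we can write $\varphi$ as the diagonal matrix
$(b,1,1)$, where $b$ is an equation for $\Delta$. (Away from $\Delta$,
the function $b$ is a unit.) To obtain quotient singularities, we will
take the cone not over $V$ itself, but over the bundle of dual conics.

Let $E=\Lambda^2F$ and $N=M^{\otimes 2}$. Then $\Lambda^2\varphi$ defines
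a quadratic form $q$ on $E$ with values in $N$. It is locally the
diagonal form $(1,b,b)$. Therefore, in suitable linear coordinates
$x,u,v$ on $E$, \'etale locally on $B$, we have
$$q=x^2-buv.$$
Let $W\subset\P(E)$ be the zero scheme of $q$. It is flat over $B$. Over
the field $\C(B)$, if $\varphi$ is diagonal with entries $a_1,a_2,a_3$,
then $q$ is diagonal with entries $a_1a_2a_3/a_i$. So the two forms are
similar, and $W$ is a variety birational to $V$. By the local equation,
the singular locus of $W$ is the smooth curve
$$\Gamma=\{b=x=uv=0\},$$
an \'etale double cover of $\Delta$.

\begin{lemma}
\label{local}
Let $U$ be a smooth affine variety, and let $b$ be a function on $U$
whose zero scheme is a smooth divisor, possibly empty. Let $U'$ be the
smooth double cover $\{\beta^2=b\}$ of $U$. Let $G\cong(\Z/2)^2$ be the
group which acts on $O(U')[r,s]$ by changing the signs of an even number
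of $\beta,r,s$. Then
$$O(U')[r,s]^G=O(U)[x,u,v]/(x^2-buv),$$
where $x=\beta rs$, $u=r^2$, and $v=s^2$.
\end{lemma}

\begin{proof}
The ring $O(U')[r,s]$ is a free $O(U)$-module on the monomials
$\beta^ir^js^k$ with $i\in\{0,1\}$ and $j,k\geq 0$. Each monomial is an
eigenvector for $G$, and it is invariant exactly when
$i\equiv j\equiv k\pmod 2$. So the invariant ring is free over
$O(U)[u,v]$ with basis $1,x$. We have $x^2=buv$, which gives the result.
\end{proof}

We now construct a family with property (1). It is a version over $B$ of
the degeneration of projective space to the cone over a hypersurface,
which was applied to rationality in \cite[section 4]{Totarohyper}.

Consider the sheaf of graded algebras $\Sym(E^*)\otimes\Sym(N^*)$ on $B$,
with $E^*$ in degree 1 and $N^*$ in degree 2. Its Proj is a bundle $P$
over $B$ with fiber $\P(1,1,1,2)$. View $q$ as a map
$N^*\arrow\Sym^2(E^*)$. Let $X\subset P\times A^1$ be defined by the
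equations $q(w)=tw$, for local sections $w$ of $N^*$. \'Etale locally on
$B$, this is the hypersurface
$$x^2-buv=tw$$
in $U\times\P(1,1,1,2)\times A^1$, with $U$ as in Lemma \ref{local}. The
equation is monic in $x$, and so the projection
$\pi\colon X\arrow B\times A^1$ is flat. Hence $f\colon X\arrow A^1$ is
flat and projective.

For $t\neq 0$, the equation eliminates $w$. So $X_t$ is isomorphic to
$\P(E)$, which is a smooth rational 4-fold.

The fiber $X_0$ is flat over $B$ with integral generic fiber, and so it
is a variety. The complement in $X_0$ of the section $\{x=u=v=0\}$ is the
total space of a line bundle over $W$. Therefore $X_0$ is birational to
$V\times\P^1$, and it is not stably rational.

To describe the singularities of $X_0$, introduce a variable $z$ with
$z^4=w$, and let $\mu_4$ act on $z$ by multiplication. By Lemma
\ref{local},
$$O(U)[x,u,v,w]/(x^2-buv)=O(U')[r,s,z]^{G\times\mu_4}.$$
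If $r,s,z$ have degree 1, then the grading on the right is twice the
grading on the left. Taking Proj, we find that
$$X_0\times_BU\cong(U'\times\P^2)/(G\times\mu_4).$$
Thus $X_0$ is an orbifold.

It remains to compute the cohomology. Let $R=\Z[1/2]$. The sheaf $O(2)$
on $P$ is a line bundle; let $h\in H^2(X,R)$ be its first Chern class. We
claim that $1,h,h^2$ restrict to a basis for the $R$-cohomology of every
fiber of $\pi$. For $t\neq 0$, the fiber is $\P^2$ and $h$ is twice the
hyperplane class. For $t=0$, the description above shows that the fiber
is homeomorphic to the quotient of $\P^2$ by a finite 2-group of linear
transformations. Since 2 is invertible in $R$ and the group acts
trivially on cohomology, pullback identifies the cohomology of the
quotient with $H^*(\P^2,R)$. Here $h$ pulls back to 4 times the
hyperplane class. That proves the claim.

By proper base change, the map
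$$(1,h,h^2)\colon R\oplus R[-2]\oplus R[-4]\arrow \mathbf{R}\pi_*R$$
is an isomorphism in the derived category of sheaves on $B\times A^1$,
and likewise over each $B\times\{t\}$. So $H^*(X,R)$ and $H^*(X_t,R)$ are
both free modules over $H^*(B,R)$ with basis $1,h,h^2$. This gives
property (1).

Next, we construct a family with property (2). Here we deform a cone by
adding a term which is linear in the cone variable, as in
\cite{Totaroterminal}.

Choose a line bundle $A$ on $B$ such that $E^*\otimes A$ is globally
generated. Let $L=N\otimes A^*$ and $Q=\P(E\oplus L)$, and now write $w$
for the projection $E\oplus L\arrow L$. For a section $\ell$ of
$E^*\otimes A$, both $q$ and $\ell w$ are quadratic forms on $E\oplus L$
with values in $N$. Define a divisor $Y_t$ in $Q$ by
$$q+t\ell w=0.$$
We take $\ell$ to be general. Then $\ell$ vanishes nowhere on $B$,
because $E$ has rank 3 and $B$ has dimension 2. By Bertini's theorem, the
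divisor $\{\ell=0\}$ in $\P(E)$ meets the curve $\Gamma$ transversely, in
a finite set $\Sigma$. We identify $\P(E)$ with the divisor $\{w=0\}$ in
$Q$.

We claim that $Y_t$ is smooth outside $\Sigma$ for $t\neq 0$. By scaling
$w$, we can assume that $t=1$. The linear system spanned by $q$ and all
the forms $\ell w$ has base locus $W\cup\P(L)$. So $Y_1$ is smooth
outside that set, by Bertini's theorem. Along the section $\P(L)$ we can
set $w=1$, and then the equation has nonzero linear part $\ell$ in the
fiber coordinates. At a point of $W$, the differential of the equation is
$dq+\ell\,dw$. That is zero only if the point lies in $\Gamma$ and
$\ell$ vanishes there. The claim follows.

Let $p$ be a point of $\Sigma$. After switching $u$ and $v$ if necessary,
we can work in the chart $v=1$, where $\Gamma$ is defined in $\P(E)$ by
$x=b=u=0$. By transversality, the functions $x,b,u,\ell,w$ are \'etale
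coordinates on $Q$ at $p$. In these coordinates, $Y_t$ is the quadric
cone
$$x^2-bu+t\ell w=0.$$
In particular, $Y_t$ has multiplicity 2 at $p$ for every $t$, including
$t=0$.

Let $\widetilde{Q}$ be the blow-up of $Q$ at $\Sigma$, and let $X_t$ be
the strict transform of $Y_t$. For every $t$, this is the total transform
minus twice the exceptional divisor. So the divisors $X_t$ lie in one
pencil on $\widetilde{Q}$, and they form a flat projective family
$X\subset\widetilde{Q}\times A^1$. Near the exceptional divisor over $p$,
the variety $X_t$ is \'etale locally the total space of $O(-1)$ over the
quadric $\{x^2-bu+t\ell w=0\}$ in $\P^4$.

For $t\neq 0$, that quadric is smooth, and so $X_t$ is smooth. The
equation of $Y_t$ is linear in $w$, and its coefficients $q$ and $t\ell$
have no common divisor of zeros. So $Y_t$ is irreducible, and projection
from $\P(L)$ is a birational map from $Y_t$ to $\P(E)$. Thus $X_t$ is
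rational.

Finally, $Y_0$ is a cone over $W$ relative to $B$. So $X_0$ is birational
to $V\times\P^1$ and is not stably rational. In the chart $w=1$, the
variety $Y_0$ is $\{x^2=buv\}$, which is an orbifold by Lemma
\ref{local}. The rest of $Y_0$ is covered by the charts $v=1$ and $u=1$.
There $Y_0$ is either smooth or locally the product of a smooth variety
with the surface $\{x^2=bu\}=A^2/\{\pm1\}$. The same description applies
to the quadric $\{x^2=bu\}$ in $\P^4$, and hence to $X_0$ along the
exceptional divisors. So $X_0$ is an orbifold. It is a divisor in the
smooth variety $\widetilde{Q}$, and therefore Gorenstein. Since a
Gorenstein klt variety is canonical, property (2) holds.
\end{proof}

\section{Terminal orbifolds}

Both limits above are singular in codimension 2. We now check that this
cannot be avoided. The argument combines Schlessinger's rigidity of
quotient singularities \cite{Schlessinger} with the theorem of Kontsevich
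and Tschinkel.

\begin{theorem}
\label{rigid}
Let $f\colon X\arrow C$ be a flat projective morphism to a smooth
connected complex curve, and let $0$ be a point of $C$. Suppose that the
fiber $X_0$ is an orbifold whose singular locus has codimension at least
3. If the geometric generic fiber of $f$ is rational, then $X_0$ is
rational.
\end{theorem}

A terminal variety is smooth in codimension 2
\cite[Corollary 5.18]{KM}. So the theorem applies to all terminal
orbifolds.

\begin{proof} (Theorem \ref{rigid})

We recall Schlessinger's argument, in order to make clear that the
singularities need not be isolated.

\begin{lemma}
\label{ext}
Let $Z$ be an affine orbifold whose singular locus $S$ has codimension at
least 3. Then $\Ext^1(\Omega^1_Z,O_Z)=0$.
\end{lemma}

\begin{proof}
The statement is \'etale local. By the Chevalley--Shephard--Todd theorem,
we can assume that $Z=A^n/H$ for a finite linear group $H$ with no
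pseudo-reflections, and then $H$ acts freely outside the inverse image
$S'$ of $S$. Since $Z$ is normal, $O_Z$ has depth at least 2 along $S$.
So restriction to $Z-S$ is injective on $\Ext^1(\Omega^1_Z,O_Z)$. Its
target is
$$H^1(Z-S,T_Z)=H^1(A^n-S',T_{A^n})^H.$$
This group is zero, because $S'$ has codimension at least 3 in $A^n$.
\end{proof}

Let $p$ be a point of $X_0$, and let $t$ be a local parameter on $C$ at
0. Choose an affine neighborhood of $p$ in $X$, and let $Z$ be its
intersection with $X_0$. The extensions of the trivial deformation of $Z$
over $\C[t]/(t^m)$ to a deformation over $\C[t]/(t^{m+1})$ are classified
by $\Ext^1(\Omega^1_Z,O_Z)$ \cite[sections 5 and 10]{Hartshorne}. By
Lemma \ref{ext}, a trivialization of our family modulo $t^m$ therefore
extends to a trivialization modulo $t^{m+1}$. It follows that the
completed local rings of $X$ at $p$ and of $X_0\times C$ at $(p,0)$ are
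isomorphic over $\C[[t]]$. By Artin approximation
\cite[Corollary 2.6]{Artin}, these two points have a common \'etale
neighborhood $U$ over $C$. Since $f$ is proper, we can shrink $C$ around
0 so that such neighborhoods cover $X$.

Let $\widetilde{X}\arrow X$ and $\widetilde{X_0}\arrow X_0$ be the
projective resolutions given by a resolution procedure that commutes with
smooth morphisms \cite[Theorem 3.36]{Kollarres}. Both $U\arrow X$ and
$U\arrow X_0$ are smooth, and so
$$\widetilde{X}\times_XU\cong
(\widetilde{X_0}\times C)\times_{X_0\times C}U.$$
Hence $\widetilde{X}\arrow C$ is smooth and projective, and its fiber
over 0 is a resolution of $X_0$.

After replacing $C$ by a finite cover, the generic fiber of
$\widetilde{X}\arrow C$ is rational over the function field of $C$.
Kontsevich and Tschinkel showed that if two smooth proper families over a
smooth connected complex curve have birational generic fibers, then their
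fibers over each closed point are birational \cite[Theorem 1]{KT}.
Applying that to $\widetilde{X}$ and a constant family of projective
spaces, we conclude that $X_0$ is rational.
\end{proof}

\section{Conic bundles as limits}

If the general fiber is allowed to be an orbifold, then the first
construction in Theorem \ref{main} works for any conic bundle, with no
condition on the base or the discriminant.

\begin{theorem}
\label{conic}
Let $V\arrow B$ be a morphism of complex varieties whose generic fiber is
a smooth conic. Then there is a flat projective morphism
$X\arrow A^1_{\C}$ whose fibers are all orbifolds, such that $X_t$ is
birational to $B\times\P^2$ for every $t\neq 0$, and $X_0$ is birational
to $V\times\P^1$.
\end{theorem}

\begin{proof}
Let $K=\C(B)$, and write the generic fiber as the conic
$ax^2+by^2+z^2=0$ with $a,b\in K^*$. Let $G$ be the Galois group of
$K'=K(\sqrt{a},\sqrt{b})$ over $K$. By equivariant resolution of
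singularities, $K'$ is the function field of a smooth projective
$G$-variety $B'$. Define a flat family
$$Y=\{x^2+y^2+z^2=tw\}\subset\P(1,1,1,2)\times A^1.$$
Let $G$ act on $x$ and $y$ by the same signs as on $\sqrt{a}$ and
$\sqrt{b}$, fixing $z$, $w$, and $t$. Let $X=(B'\times Y)/G$. Since we
are in characteristic zero, $X$ is flat over $A^1$ with fibers
$X_t=(B'\times Y_t)/G$.

In the invariant coordinates $x'=x/\sqrt{a}$ and $y'=y/\sqrt{b}$, the
generic fiber of $X_t\arrow B'/G$ is the surface
$$a(x')^2+b(y')^2+z^2=tw$$
in $\P(1,1,1,2)$ over $K$. For $t\neq 0$ this is $\P^2_K$, and for $t=0$
it is a cone over the given conic. So the fibers have the birational
types we want.

For $t\neq 0$, the variety $X_t=(B'\times\P^2)/G$ is an orbifold. For
$t=0$, the substitution
$$x=r^2-s^2,\qquad y=i(r^2+s^2),\qquad z=2rs,\qquad w=e^4$$
identifies the homogeneous coordinate ring of $Y_0$ with the subring of
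$\C[r,s,e]$ invariant under $\{\pm1\}$ acting on $(r,s)$ and $\mu_4$
acting on $e$. Changing the sign of $x$ lifts to $(r,s)\mapsto(s,r)$, and
changing the sign of $y$ lifts to $(r,s)\mapsto(is,-ir)$. So the lifts of
the elements of $G$ form a finite subgroup $\widetilde{G}$ of $GL_2(\C)$,
an extension of $G$ by $\{\pm1\}$. Then
$X_0=(B'\times\P^2)/(\widetilde{G}\times\mu_4)$, which is an orbifold.
\end{proof}

\begin{corollary}
\label{uni}
If unirationality specializes in flat projective families of orbifolds,
then every conic bundle over a unirational complex variety is
unirational.
\end{corollary}

\begin{proof}
Apply Theorem \ref{conic} with $B$ unirational. The family is constant
over $A^1-0$, with unirational fiber. So the hypothesis implies that
$V\times\P^1$ is unirational, and hence so is $V$.
\end{proof}

Conic bundles over $\P^2$ with very general discriminant of large degree
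are widely expected not to be unirational. We therefore expect that
unirationality does not specialize among orbifolds, but we have not
proved that.

\end{document}
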